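\documentclass[envcountsame,runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{myclaim}[theorem]{Claim}

\begin{document}
\title{Existence and Uniqueness of Computable Structures on Topological Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Computable Structures on Topological Manifolds}
\institute{}
\maketitle

\begin{abstract}
A manifold is called computable if it carries an atlas whose transition maps a Turing machine can evaluate to any precision. Smooth, piecewise linear and Lipschitz structures may fail to exist on a given topological manifold, and may fail to be unique.

We show that neither failure occurs for computable structures. Every compact topological manifold, in any dimension including four, has a computable atlas, unique up to computable homeomorphism. Every homeomorphism between closed computable manifolds is a uniform limit of computable homeomorphisms. Local versions of these results hold without compactness. Moreover, a closed manifold in Euclidean space can be computably parametrized iff it is a computable set with a computable modulus of local contractibility.
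\end{abstract}

\section{Introduction}

A manifold is usually handed to an algorithm as a finite simplicial complex. This excludes some compact topological manifolds: the $E_8$ manifold of \textsc{Freedman} \cite{Freedman,FQ} cannot be triangulated, and there are such examples in every higher dimension \cite{Manolescu}. It also excludes some homeomorphisms, since homeomorphic piecewise linear (PL) manifolds need not be PL homeomorphic \cite{KS}.

Computable Analysis offers a more generous format. A map $f:S\to\IR^b$ on a set $S\subseteq\IR^a$ is \emph{computable} if a Turing machine converts rational approximations, with error bounds, to any $x\in S$ into such approximations to $f(x)$ \cite{Weihrauch}. \textsc{Aguilar} and \textsc{Conde} \cite{AC} introduced computability as a structure on manifolds, parallel to smooth and PL structures. We use finite atlases, together with a local variant that suits non-compact manifolds.

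\begin{definition}\label{defAtlas}
\begin{enumerate}
\item[a)] A map $f:S\to\IR^b$ is \emph{locally computable} (l.c.) if each point has a neighborhood in $S$ on which $f$ is computable. An atlas is l.c.\ if its transition maps are. An \emph{l.c.\ manifold} is a manifold with such an atlas. A map between l.c.\ manifolds is l.c.\ if it is continuous and l.c.\ in charts.
\item[b)] A finite atlas of charts $\varphi_i:U_i\to\IR^n$ is \emph{computable} if all sets $\varphi_i(U_i\cap U_j)$ are r.e.\ open\footnote{That is, unions of computable sequences of rational open cubes. For charts at the boundary of a manifold, all cubes are intersected with the half-space $\{y_n\le0\}$.} and $\varphi_j\varphi_i^{-1}$ is computable on them. A \emph{computable manifold} is a manifold with such an atlas. A map $f$ between computable manifolds is \emph{computable} if all its chart expressions $\psi_jf\varphi_i^{-1}$ are computable and have r.e.\ open domains.
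\end{enumerate}
\end{definition}

The first two questions about any structure on manifolds are whether it exists and whether it is unique. To our knowledge both have remained open for computable structures. Counting does not rule out existence, because there are only countably many compact manifolds \cite{CK}. Compact PL manifolds evidently have computable atlases. Outside dimension four, \textsc{Sullivan} \cite{Sullivan} proved existence and uniqueness of Lipschitz structures, but in dimension four both fail even for quasiconformal ones \cite{DS}. Related work in computability theory treats manifolds given as subsets of metric spaces \cite{Miller,Iljazovic}, and obtains arithmetical triangulations of surfaces given by a computable metric \cite{HM}.

We answer both questions in all dimensions.

\begin{theorem}\label{thMain}
\begin{enumerate}
\item[a)] Every topological manifold, with or without boundary, has an l.c.\ atlas. Every compact one has a computable atlas.
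\item[b)] Let $h:M\to N$ be a homeomorphism between l.c.\ manifolds without boundary which is l.c.\ near a closed, possibly empty set $A\subseteq M$. Let $d$ be a compatible metric on $N$ and $\eps:M\to(0,\infty)$ continuous. Then there is an l.c.\ homeomorphism $h':M\to N$ which equals $h$ near $A$ and satisfies $d\big(h'(x),h(x)\big)<\eps(x)$ for all $x$.
\item[c)] If two compact computable manifolds, with or without boundary, are homeomorphic, then there is a computable homeomorphism between them with computable inverse.
\end{enumerate}
\end{theorem}

Thus the $E_8$ manifold is computable, and exotic pairs of closed smooth $4$-manifolds are computably homeomorphic.

The proof is a search through rational polynomial maps. It needs a semi-decidable test which guarantees that such a map is within a given distance of a chart. The $\alpha$-approximation theorem gives a guarantee of this kind, but with an unspecified tolerance for each precision, and infinitely many unspecified numbers are useless to a machine. By rescaling we arrange that two constants, depending only on the dimension, serve for all precisions.

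Section~\ref{secClassical} carries out this purely topological step. Section~\ref{secTools} collects tools from computability, and Section~\ref{secCharts} makes a single chart computable. Theorem~\ref{thMain} follows in Section~\ref{secGlobal}. Section~\ref{secSubsets} characterizes the closed manifolds in Euclidean space that can be computably parametrized.

Throughout, manifolds are Hausdorff and second countable, and have no boundary unless we say otherwise. The case of dimension zero is trivial, so let $n\ge1$. We write $|\cdot|$ for the maximum norm, $C(z,t)=\{y:|y-z|\le t\}$, and $S^t=\{y:\dist(y,S)\le t\}$.

\section{Classical Approximation Theorems}\label{secClassical}

Give $S^n=\IR^n\cup\{\infty\}$ the spherical metric. A continuous $u:S^n\to S^n$ is a \emph{$\delta$-equivalence} if there are a continuous $v:S^n\to S^n$, a homotopy from $uv$ to $\id$ whose tracks have diameter $<\delta$, and a homotopy from $\id$ to $vu$ whose tracks have $u$-images of diameter $<\delta$. We rely on two deep results.

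\begin{fact}\label{facTop}
\begin{enumerate}
\item[a)] For every $\alpha>0$ there is $\delta>0$ such that each $\delta$-equivalence $S^n\to S^n$ is within $\alpha$ of a homeomorphism.
\item[b)] Let $U,V\subseteq\IR^n$ be open, $K\subseteq U$ compact, $D\subseteq V$ closed in $\IR^n$, and $\eps>0$. There is $\delta>0$ with the following property. For each embedding $e:U\to\IR^n$ with $|e-\id|<\delta$ and $e=\id$ on $U\cap V$, there is a homeomorphism $\theta$ of $\IR^n$ with $|\theta-\id|<\eps$ which equals $e$ on $K$, and equals the identity on $D$ and outside a compact subset of $U$.
\end{enumerate}
\end{fact}

Item a) is a special case of the $\alpha$-approximation theorem. It is due to \textsc{Chapman} and \textsc{Ferry} \cite{CF} for $n\ge5$. See \cite{FW} for $n=4$, where it rests on the work of Freedman and Quinn \cite{FQ}, and \cite{Jak2,Jak3} for $n=2,3$. The case $n=1$ is elementary.

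Item b) is the extension form of \textsc{Theorem~5.1} of \textsc{Edwards} and \textsc{Kirby} \cite{EK}; see also \cite{Cernavskii}. That theorem deforms $e$, with compact support and through embeddings near the inclusion, to an embedding $e_1$ fixing $K$ and $U\cap D$ pointwise. One takes $\theta=ee_1^{-1}$, extended by the identity. These papers also show that sufficiently close homeomorphisms between closed manifolds are isotopic.

We combine a) and b) into a statement whose constants do not depend on the size of the region concerned. It can therefore be applied at every scale.

\begin{lemma}\label{lemScale}
There are an integer $R\ge40$ and a rational $c\in(0,1)$, depending only on $n$, for which the following holds. Let $Z_0\subseteq Z\subseteq\IZ^n$ be finite, and let $Q\subseteq\IR^n$ contain $C(z,2R)$ for all $z\in Z$. Let $u:Q\to\IR^n$ be continuous with
\[
|u-\id|<3\ \text{ on }Q,\qquad |u-\id|<c\ \text{ on }C(z,2)\text{ for }z\in Z_0 .
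\]
Suppose that for each $z\in Z$ there are continuous maps $v_z:C(z,R)\to Q$ and $H_z:u^{-1}\big(C(z,R)\big)\times[0,1]\to Q$ satisfying
\begin{equation}\label{eqEquiv}
\begin{gathered}
H_z(y,0)=y,\qquad H_z(y,1)=v_z(u(y)),\\
|u(v_z(y))-y|<c,\qquad |u(H_z(y,t))-u(y)|<c .
\end{gathered}
\end{equation}
Then there is an embedding $\kappa:\bigcup_{z\in Z}C(z,1)\to Q$ with $|u\kappa-\id|\le\frac12$ which is the identity on $C(z,1)$ for all $z\in Z_0$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lemScale}}

We first find an embedding over each cube, and then glue.

\begin{myclaim}\label{clLocal}
Given $\eta\in(0,\frac12)$, one can choose $R$ and $c\le\eta$ so that, under the hypotheses of Lemma~\ref{lemScale}, each $z\in Z$ admits an embedding $G_z:C(z,4)\to Q$ with
\begin{equation}\label{eqLocal}
|uG_z-\id|<\eta\qquad\text{and}\qquad u^{-1}\big(C(z,3)\big)\subseteq G_z\big(C(z,4)\big).
\end{equation}
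\end{myclaim}

\begin{proof}
Assume $z=0$ and drop the index. Choose $\alpha>0$ such that any point at spherical distance at most $\alpha$ from some $y\in C(0,4)$ lies in $\IR^n$ and has $|\cdot|$-distance less than $\eta$ from $y$. Take $\delta$ from Fact~\ref{facTop}a).

The hypotheses give $|v(y)-y|<4$ and $|H(y,t)-y|<7$. Let $\chi:\IR^n\to[0,1]$ be continuous, equal to $1$ on $C(0,R/2)$ and to $0$ outside $C(0,R-4)$. Define on all of $\IR^n$
\[
\hat u=\id+\chi\cdot(u-\id),\quad \hat v=\id+\chi\cdot(v-\id),\quad
\hat H(y,t)=y+\chi(y)\big(H(y,t)-y\big).
\]

Join $\hat u\hat v$ to $\id$ by the straight-line homotopy. If $|y|\le R/2-4$, then $\hat u\hat v(y)=uv(y)$, so the track of $y$ has diameter $<c$. All other tracks avoid $C(0,R/2-11)$.

Join $\id$ to $\hat v\hat u$ by $\hat H$ followed by the straight-line homotopy. This moves points by less than $7$. If $|y|\le R/2-7$, the second part is stationary and the track of $y$ is that of $H$. It lies in $C(0,R/2)$, where $\hat u=u$, so its $\hat u$-image has diameter $<2c$. The $\hat u$-images of all other tracks avoid $C(0,R/2-17)$.

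All these maps and homotopies move points by a bounded amount, so they extend continuously to $S^n$ by fixing $\infty$. For $c$ small and $R$ large, both the sets of diameter $<2c$ and the complement of $C(0,R/2-17)$ have spherical diameter $<\delta$. Then $\hat u$ is a $\delta$-equivalence, hence within $\alpha$ of a homeomorphism $W$ of $S^n$.

Let $G$ be the restriction of $W^{-1}$ to $C(0,4)$. For $y\in C(0,4)$ we have $|\hat uG(y)-y|<\eta$. Hence $|G(y)|<8$, so $G(y)\in Q$ and $\hat uG(y)=uG(y)$. Conversely, let $y'\in Q$ with $|u(y')|\le3$. Then $|y'|<6$ and $\hat u(y')=u(y')$, so $W(y')\in C(0,4)$.
\qed\end{proof}

The gluing is the usual application of local contractibility, as in \cite{CK}. We perform it in a number of rounds that depends only on $n$.

\begin{myclaim}\label{clGlue}
There is $\eta\in(0,\frac12)$, depending only on $n$, such that $\kappa$ exists whenever there are embeddings $G_z$ satisfying \eqref{eqLocal}, and $|u-\id|<\eta$ on $C(z,2)$ for all $z\in Z_0$.
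\end{myclaim}

\begin{proof}
Divide $Z\setminus Z_0$ into classes $Z_1,\ldots,Z_J$, $J=6^n$, according to residues modulo $6$. Put
\[
t_i=2-i/J,\qquad S_i(t)=\bigcup\{C(z,t):z\in Z_0\cup\dots\cup Z_i\}.
\]
Set $\eta_J=1/(4J)$. Numbers $\eta_{i-1}\le\eta_i/2$ will be specified below in descending order, and $\eta:=\eta_0$. We construct embeddings $\kappa_i:S_i(t_i)\to Q$ with $|u\kappa_i-\id|<\eta_i$, starting from the inclusion $\kappa_0$.

Suppose $\kappa_{i-1}$ is given. For $z\in Z_i$ let
\[
T_z=S_{i-1}(t_{i-1})\cap C(z,t_{i-1}),\qquad
T'_z=S_{i-1}(t_i)\cap C\big(z,t_i+\tfrac1{2J}\big).
\]
Then $T'_z$ is a compact subset of $\inte T_z$. By \eqref{eqLocal}, $e_z=G_z^{-1}\kappa_{i-1}$ is a well-defined embedding of $T_z$ with $|e_z-\id|<\eta+\eta_{i-1}\le2\eta_{i-1}$.

Up to translation only finitely many pairs $(T_z,T'_z)$ can occur, whatever $Z$ and $Z_0$ are. So Fact~\ref{facTop}b), with $V=D=\emptyset$, lets us choose $\eta_{i-1}$ in terms of $n$, $i$ and $\eta_i$ alone such that $e_z|_{T'_z}$ extends to a homeomorphism $\theta_z$ of $\IR^n$ with $|\theta_z-\id|<\eta_i/2$. Define
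\[
\kappa_i=\kappa_{i-1}\ \text{ on }S_{i-1}(t_i),\qquad
\kappa_i=G_z\theta_z\ \text{ on }C(z,t_i)\text{ for }z\in Z_i .
\]
The new cubes have mutual distance at least $2$, and the two formulas agree on $T'_z$. So $\kappa_i$ is well defined and continuous, and $|u\kappa_i-\id|<\eta_i$.

If $\kappa_i(y)=\kappa_i(y')$, then $|y-y'|<2\eta_i\le1/(2J)$. Hence both points lie in $S_{i-1}(t_i)$, or both lie in one set $C(z,t_i)\cup T'_z$. In either case $y=y'$. Thus $\kappa_i$ is an embedding, and $\kappa=\kappa_J$ has the required properties.
\qed\end{proof}

Lemma~\ref{lemScale} follows by applying Claim~\ref{clLocal} with the $\eta$ of Claim~\ref{clGlue}.

\section{Computable Atlases, Computable Retracts}\label{secTools}

Call a compact $P\subseteq\IR^a$ \emph{effectively compact} if its finite covers by rational open cubes can be enumerated. Rational closed cubes have this property, and it is preserved by finite unions, products and computable images. We use the following standard principle throughout \cite{Weihrauch}: if a property of $x\in P$ and of further parameters is semi-decidable, then so is its validity for \emph{all} $x\in P$.

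\begin{lemma}\label{lemBasic}
\begin{enumerate}
\item[a)] An l.c.\ map on a compact set is computable.
\item[b)] A computable injection $f$ on an effectively compact set $P$ has a computable inverse. In particular, the inverse of an l.c.\ homeomorphism between l.c.\ manifolds is l.c.
\item[c)] A compact l.c.\ manifold has a computable atlas compatible with the given one.
\item[d)] An l.c.\ map $f:M\to N$ between compact computable manifolds is computable.
\end{enumerate}
Here the manifolds may have boundary.
\end{lemma}

\begin{proof}
a) Cover the set by finitely many rational open cubes such that the map is computable on its part in each. Search for a cube containing the argument.

b) This is the computability of unique zeros; cf.\ \cite[Section~4.3]{Ziegler}. A rational open cube $I$ contains $f^{-1}(y)$ iff every $x\in P$ satisfies $x\in I$ or $f(x)\ne y$, which is semi-decidable.

c) After rational rescalings and translations, choose finitely many charts $\varphi_i$ whose images contain $C(0,2)$ and such that the sets $U_i=\varphi_i^{-1}(\inte C(0,1))$ cover. The map $\tau=\varphi_j\varphi_i^{-1}$ is l.c.\ near the compact set $\varphi_i(\overline U_i\cap\overline U_j)$. By a) it is computable on a finite union $W$ of rational open cubes containing that set. Hence $\varphi_i(U_i\cap U_j)=\{y\in W:|y|<1,\ |\tau(y)|<1\}$ is r.e.\ open.

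d) Cover $M$ by finitely many sets $\varphi_i^{-1}(I)$, where $I$ is a rational open cube on which some $\psi_jf\varphi_i^{-1}$ is defined and computable. Given $x$ in any chart, search for one of these sets containing $x$ and compute $\psi_jf(x)$. The atlas of $N$ then lets us semi-decide whether $f(x)$ lies in any prescribed chart, and compute its coordinates there.
\qed\end{proof}

It is convenient to work with subsets of Euclidean space.

\begin{definition}
A set $X\subseteq\IR^m$ is a \emph{computable local retract} if each of its points lies in a rational open cube $O$ admitting a computable map $r:O\to X$ that fixes $O\cap X$ pointwise.
\end{definition}

This property passes to relatively open subsets. Each point of such an $X$ has arbitrarily small effectively compact neighborhoods, namely the images under $r$ of small rational closed cubes. So each compact subset of $X$ has such neighborhoods, too.

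\begin{lemma}\label{lemEmbed}
Every relatively compact open subset $V$ of an l.c.\ manifold admits an l.c.\ homeomorphism $\iota$, with l.c.\ inverse, onto a computable local retract.
\end{lemma}

\begin{proof}
We use the classical embedding by bump functions; see \cite{AC} for an embedding theorem for compact computable manifolds. Choose finitely many charts $\varphi_i$ whose images contain $C(0,3)$ and such that the sets $\varphi_i^{-1}(C(0,1))$ cover $V$. Let $\lambda_i=\max(0,2-|\varphi_i|)$, extended by zero. Then $\iota=(\lambda_i,\lambda_i\varphi_i)_i$ is l.c.

Given $x\in V$, choose $i$ with $\lambda_i(x)>0$. On a small rational cube $O$ around $\iota(x)$, the formula $s\big((t_j,z_j)_j\big)=\varphi_i^{-1}(z_i/t_i)$ defines an l.c.\ map into $V$. It satisfies $s\iota(x')=x'$ whenever $\iota(x')\in O$. So $\iota$ is an embedding with l.c.\ inverse, and after shrinking $O$ we may take $r=\iota s$.
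\qed\end{proof}

\section{Effective Approximation of Charts}\label{secCharts}

The next theorem is the core of the paper. It says that an arbitrary chart becomes computable after a small change of coordinates.

\begin{theorem}\label{thChart}
Let $X\subseteq\IR^m$ be a computable local retract and $h:X\to\Omega$ a homeomorphism onto an open subset of $\IR^n$. Let $K\subseteq\Omega$ be compact, and let $D\subseteq\IR^n$ be closed with $h$ l.c.\ near $h^{-1}(D)$.

Then there are homeomorphisms $\theta$ of $\IR^n$, arbitrarily close to the identity and equal to it near $D$ and outside a compact subset of $\Omega$, such that $\theta h$ is l.c.\ near $h^{-1}(K)$.
\end{theorem}

We derive it from the following statement.

\begin{proposition}\label{proChart}
Let $h:X\to\Omega$ be as above. Let $A\subseteq L\subseteq\Omega$ be finite unions of rational closed cubes, with $h$ l.c.\ near $h^{-1}(A)$. For each $\delta>0$ there is a computable injection $f:h^{-1}(L)\to\IR^n$ with $|f-h|<\delta$ and $f=h$ on $h^{-1}(A)$.
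\end{proposition}

\begin{proof}[Theorem~\ref{thChart}]
Choose finite unions $L',A\subseteq\Omega$ of rational closed cubes with $K\subseteq\inte L'$ and $L'\cap D\subseteq\inte A$, such that $h$ is l.c.\ near $h^{-1}(A)$. Put $U=\inte L'$ and $V=\IR^n\setminus(L'\setminus\inte A)$. Then $V$ is an open neighborhood of $D$, and $U\cap V\subseteq A$.

Take $\delta$ from Fact~\ref{facTop}b), applied to a compact neighborhood of $K$ in $U$ and a closed neighborhood of $D$ in $V$. Take $f$ from Proposition~\ref{proChart} with $L=L'\cup A$. The embedding $e=fh^{-1}|_U$ then yields a homeomorphism $\theta$ with $\theta h=f$ near $h^{-1}(K)$.
\qed\end{proof}

The rest of this section proves Proposition~\ref{proChart}.

\subsection{Good Maps and a Test for Them}

We first fix a finite amount of data for the algorithm. None of it needs to be found effectively.

Let $R$ and $c$ be as in Lemma~\ref{lemScale}. Choose a rational $\sigma>0$ such that $L^{2\sigma}\subseteq\Omega$ and $h$ is l.c.\ near $h^{-1}(A^{2\sigma})$. By Lemma~\ref{lemBasic}a,b), $h^{-1}$ is computable on $A^{2\sigma}$. Choose effectively compact sets $P_0,P\subseteq X$ with
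\[
h^{-1}(L)\subseteq P_0\subseteq h^{-1}(L^{\sigma/2}),\qquad h^{-1}(L^{2\sigma})\subseteq P .
\]
Cover $P$ by finitely many rational open cubes $O_a$ with computable maps $r_a:O_a\to X$ fixing $O_a\cap X$. Choose a rational $\eps_0>0$ with $5\eps_0<\delta$ and $6R\eps_0\le\sigma$, so small that
\begin{equation}\label{eqLebesgue}
\text{every $S\subseteq P$ with $\operatorname{diam}h(S)\le3R\eps_0$ lies in some $O_a$.}
\end{equation}
For $j\in\IN$ put
\[
\eps_j=2^{-j}\eps_0,\quad \rho_j=\sigma+6R\eps_j,\quad L_j=L^{\rho_j},\quad A_j=A^{\rho_j},
\]
and let $\Gamma_j=\eps_j\IZ^n\cap L^{\rho_{j+1}+\eps_j}$. Since $\rho_j-\rho_{j+1}=3R\eps_j$, we have
\begin{equation}\label{eqGrid}
L_{j+1}\subseteq\bigcup_{z\in\Gamma_j}C(z,\eps_j),\qquad C(z,2R\eps_j)\subseteq L_j\quad\text{for }z\in\Gamma_j .
\end{equation}
Below, \emph{polynomial} means a polynomial map with rational coefficients.

\begin{definition}\label{defGood}
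A polynomial $f:\IR^m\to\IR^n$ is \emph{$j$-good} if there is a topological embedding $G:L_j\to P$ such that
\begin{enumerate}
\item[G1)] $|fG-\id|\le\eps_j$ on $L_j$;
\item[G2)] every $x\in P$ with $f(x)\in L^{\rho_j-14\eps_j}$ belongs to $G(L_j)$;
\item[G3)] $G=h^{-1}$ on $A_j$.
\end{enumerate}
It \emph{passes test $j$} if
\begin{enumerate}
\item[T1)] $|f(h^{-1}(y))-y|<c\eps_j$ for all $y\in A_j$,
\end{enumerate}
and for each $z\in\Gamma_j$ there are an index $a$ and a polynomial $p:\IR^n\to\IR^m$ such that
\begin{enumerate}
\item[T2)] all $y\in C(z,R\eps_j)$ satisfy $p(y)\in O_a$ and $|f(r_a(p(y)))-y|<c\eps_j$;
\item[T3)] for all $x\in P$ and $t\in[0,1]$, either $f(x)\notin C(z,R\eps_j)$, or the point $x_t=(1-t)x+t\,p(f(x))$ satisfies $x_t\in O_a$ and $|f(r_a(x_t))-f(x)|<c\eps_j$.
\end{enumerate}
\end{definition}

Goodness refers to an arbitrary embedding, which the algorithm never sees. Passing test $j$, however, is semi-decidable in $(f,j)$. Indeed, the finite set $\Gamma_j$ is computable from $j$, the witnesses $(a,p)$ can be searched for, and T1)--T3) quantify semi-decidable properties over effectively compact sets.

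\subsection{Soundness and Completeness of the Test}

\begin{myclaim}\label{clSound}
Let $f$ be $j$-good. If a polynomial $f'$ passes test $j$ and $|f'-f|<2\eps_j$ on $P$, then $f'$ is $(j+1)$-good.
\end{myclaim}

\begin{proof}
Write $\eps=\eps_j$. Let $G$ witness that $f$ is $j$-good, and put $u=f'G:L_j\to\IR^n$. Then $|u-\id|<3\eps$.

Fix $z\in\Gamma_j$ with witnesses $a,p$ for $f'$, and let $B=C(z,(R+5)\eps)$. By invariance of domain $G(\inte B)$ is open in $X$. Its frontier lies in $G(\partial B)$, where $|f'-z|>(R+2)\eps$. Hence a connected subset of $X$ on which $|f'-z|<(R+1)\eps$ is contained in $G(\inte B)$ as soon as it meets that set.

Let $u(y)\in C(z,R\eps)$ and $x=G(y)$. Then $y\in\inte B$. The path $t\mapsto r_a(x_t)$ from T3) starts at $x$, so it stays in $G(\inte B)$. For $y=z$ this path ends in the connected set $r_ap\big(C(z,R\eps)\big)$, which by T2) therefore lies in $G(\inte B)$ as well. We may thus define
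\[
v_z=G^{-1}r_ap,\qquad H_z(y,t)=G^{-1}\big(r_a(x_t)\big)\quad\text{with }x=G(y).
\]
These maps satisfy \eqref{eqEquiv} with $c\eps$ in place of $c$.

Put $Z_0=\Gamma_j\cap A^{\rho_{j+1}+\eps}$. The cubes $C(z,\eps)$ with $z\in Z_0$ cover $A_{j+1}$. The corresponding cubes $C(z,2\eps)$ lie in $A_j$, where $|u-\id|<c\eps$ by G3) and T1). In view of \eqref{eqGrid}, Lemma~\ref{lemScale} applies after rescaling by $1/\eps$. It gives an embedding $\kappa:L_{j+1}\to L_j$ with
\[
|u\kappa-\id|\le\eps/2=\eps_{j+1},\qquad \kappa=\id\text{ on }A_{j+1}.
\]
So $G'=G\kappa$ satisfies G1) and G3) for $f'$ at level $j+1$.

For G2), let $x\in P$ with $f'(x)\in L^{\rho_{j+1}-7\eps}$. Then $f(x)\in L^{\rho_j-14\eps}$, so $x=G(y)$ for some $y$. From $|y-f'(x)|<3\eps$ we get $C(y,4\eps)\subseteq L_{j+1}$. Since $|\kappa-\id|<4\eps$, the map $y'\mapsto y+y'-\kappa(y')$ sends this cube into itself. By Brouwer's theorem it has a fixed point $y'$. Then $\kappa(y')=y$ and $x=G'(y')$.
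\qed\end{proof}

\begin{myclaim}\label{clComplete}
Let $f$ be $j$-good with $|f-h|<5\eps_0$ on $P$. Then there is a continuous $w:\IR^m\to\IR^n$ such that
\begin{enumerate}
\item[a)] $|w-f|\le\eps_j$, and $w$ is injective on $P_0$;
\item[b)] for each $l\ge j$, every polynomial in a suitable compact-open neighborhood of $w$ passes test $l$.
\end{enumerate}
\end{myclaim}

\begin{proof}
Let $G$ witness that $f$ is $j$-good, and put $w=G^{-1}$ on $G(L_j)$. By G1) and Tietze's theorem, $w$ extends to $\IR^m$ with $|w-f|\le\eps_j$. Since $f(P_0)\subseteq L^\sigma$, G2) gives $P_0\subseteq G(L_j)$. This proves a).

Fix $l\ge j$. We have $wh^{-1}=\id$ on $A_l$, so T1) holds for all polynomials near $w$. As $\Gamma_l$ is finite, it remains to treat T2) and T3) for a single $z\in\Gamma_l$. Put $E=C(z,(R+1)\eps_l)\subseteq L_j$.

If $x\in P$ and $w(x)\in E$, then $f(x)\in L^{\rho_{j+1}+(R+3)\eps_j}\subseteq L^{\rho_j-14\eps_j}$. By G2),
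\begin{equation}\label{eqSheet}
x\in P,\ w(x)\in E\quad\Longrightarrow\quad x=G(w(x)).
\end{equation}
Next, $|hG-\id|\le6\eps_0$, so $hG(E)$ has diameter at most $(2R+14)\eps_0$. By \eqref{eqLebesgue}, $G(E)$ lies in some $O_a$, and $wr_aG=\id$ on $E$. Choose $\tau>0$ with $G(E)^\tau\subseteq O_a$ such that
\begin{equation}\label{eqTau}
|w(r_a(q))-y|<c\eps_l/4\qquad\text{whenever }y\in E,\ |q-G(y)|\le\tau .
\end{equation}
Choose a polynomial $p$ with $|p-G|<\tau/2$ on $E$. Choose $\gamma\in(0,c\eps_l/4)$ such that $|G(y)-G(y')|<\tau/2$ for all $y,y'\in E$ with $|y-y'|<\gamma$.

Let $f'$ be a polynomial with $|f'-w|<\gamma$ on the compact set $P\cup r_a(G(E)^\tau)$. Then T2) follows from \eqref{eqTau}. For T3), let $x\in P$ with $f'(x)\in C(z,R\eps_l)$, and put $y=w(x)$. Then $y\in E$, and $x=G(y)$ by \eqref{eqSheet}. Hence $|p(f'(x))-x|<\tau$, and all points $x_t$ are within $\tau$ of $G(y)$. They lie in $O_a$, and \eqref{eqTau} gives
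\[
|f'(r_a(x_t))-f'(x)|<2\gamma+c\eps_l/4<c\eps_l ,
\]
as required.
\qed\end{proof}

\subsection{Proof of Proposition~\ref{proChart}}

The construction follows the pattern of the effective Baire category theorem. Fix a polynomial $f_0$ with $|f_0-h|<\eps_0$ on $P$. It is $0$-good, with $G=h^{-1}$. Put $j_0=0$.

Given $(f_s,j_s)$, search by dovetailing for an integer $j_{s+1}>j_s$ and a polynomial $f_{s+1}$ such that
\begin{enumerate}
\item[i)] $|f_{s+1}-f_s|<2\eps_{j_s}$ on $P$;
\item[ii)] $f_{s+1}$ passes tests $j_s,\ldots,j_{s+1}-1$;
\item[iii)] all $x,x'\in P_0$ satisfy $|x-x'|<2^{-s}$ or $|f_{s+1}(x)-f_{s+1}(x')|>10\eps_{j_{s+1}}$.
\end{enumerate}
All three conditions are semi-decidable.

Suppose inductively that $f_s$ is $j_s$-good. The earlier instances of i) give $|f_s-h|<5\eps_0$ on $P$, so Claim~\ref{clComplete} provides a map $w$. Since $w$ is injective on the compact set $P_0$, there is $j'>j_s$ with $|w(x)-w(x')|>11\eps_{j'}$ for all $x,x'\in P_0$ at distance at least $2^{-s}$. This $j'$ and any polynomial sufficiently near $w$ satisfy i)--iii). By the Weierstrass theorem such polynomials exist, so the search terminates.

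Whatever pair it returns, $f_{s+1}$ is $j_{s+1}$-good. To see this, apply Claim~\ref{clSound} once to $(f_s,f_{s+1})$ and then repeatedly to $(f_{s+1},f_{s+1})$. Thus the algorithm produces an infinite sequence.

By i), this sequence converges on $P$ to a map $f$ with $|f-f_s|\le4\eps_{j_s}$. So $f$ is computable, and $|f-h|\le5\eps_0<\delta$. By T1), $f=h$ on $h^{-1}(A)$. Finally let $x\ne x'$ in $P_0$ and choose $s$ with $|x-x'|\ge2^{-s}$. Then iii) gives
\[
|f(x)-f(x')|>(10-8)\,\eps_{j_{s+1}}>0 .
\]
Hence $f$ is injective on $P_0\supseteq h^{-1}(L)$.\qed

\section{Computable Structures Exist and Are Unique}\label{secGlobal}

We prove the approximation statement first, since the other two follow from it.

\subsection{Proof of Theorem~\ref{thMain}b)}

\begin{myclaim}\label{clStep}
Let $g:M\to N$ be a homeomorphism which is l.c.\ near a closed set $B$. Let $U\subseteq N$ be open, with compact closure inside the domain of a chart $\psi$, and let $K\subseteq g^{-1}(U)$ be compact. Then there are homeomorphisms $\Theta$ of $N$, arbitrarily close to the identity and compactly supported in $U$, such that $\Theta g$ equals $g$ near $B$ and is l.c.\ near $B\cup K$.
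\end{myclaim}

\begin{proof}
Take $\iota:g^{-1}(U)\to X$ from Lemma~\ref{lemEmbed}. Apply Theorem~\ref{thChart} to $\psi g\iota^{-1}:X\to\psi(U)$, the compact set $\psi g(K)$ and the closed set $\psi(g(B)\cap\overline U)$. Let $\Theta=\psi^{-1}\theta\psi$ on $U$, extended by the identity.
\qed\end{proof}

Replace $A$ by a closed neighborhood near which $h$ is still l.c. Choose a locally finite cover $U_1,U_2,\ldots$ of $N$ by connected open sets with compact closures inside charts. Choose compact sets $K_i\subseteq h^{-1}(U_i)$ whose interiors cover $M$. After decreasing $\eps$, every map that is pointwise within $\eps$ of $h$ sends each $K_i$ into $U_i$.

Start from $h_0=h$. Claim~\ref{clStep} gives homeomorphisms $h_i$ such that
\begin{itemize}
\item $h_i$ is l.c.\ near $A\cup K_1\cup\dots\cup K_i$;
\item $h_i=h_{i-1}$ on $A\cup K_1\cup\dots\cup K_{i-1}$;
\item $d\big(h_i(x),h_{i-1}(x)\big)<2^{-i-1}\eps(x)$ for all $x$.
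\end{itemize}
The sequence is eventually constant on each compact set. Its limit $h'$ is therefore an l.c.\ open injection, equal to $h$ on $A$ and within $\eps$ of $h$.

Because $h'(K_i)\subseteq U_i$ and the cover is locally finite, $h'$ is proper. So its image is closed as well as open. The image meets every component of $N$, since $h'(x)$ and $h(x)$ always lie in a common connected set $U_i$. Hence $h'$ is a homeomorphism.\qed

\subsection{Proof of Theorem~\ref{thMain}a)}

For $M$ without boundary we show more: every l.c.\ atlas on an open subset $V\subseteq M$ extends to $M$.

Let $\varphi:U\to\IR^n$ be any topological chart onto $\IR^n$, and put $\Omega=\varphi(U\cap V)$. The restriction $\varphi:U\cap V\to\Omega$ is a homeomorphism between l.c.\ manifolds. By b) there is an l.c.\ homeomorphism $\varphi':U\cap V\to\Omega$ with
\[
|\varphi'(x)-\varphi(x)|<\min\big\{1,\dist(\varphi(x),\IR^n\setminus\Omega)\big\}.
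\]
Extend $\varphi'$ by $\varphi$ on $U\setminus V$. The result is a continuous bijection $U\to\IR^n$, hence a chart by invariance of domain. By Lemma~\ref{lemBasic}b), adding it to the given atlas yields an l.c.\ atlas on $U\cup V$. Repeat this along a countable cover of $M$ by charts.

If $M$ has boundary, first give $\partial M$ an l.c.\ atlas. Put the product atlas on an open collar $\partial M\times[0,1)$, which exists by \cite{Brown}. Then extend from $\partial M\times(0,1)$ to the interior of $M$. For compact $M$, Lemma~\ref{lemBasic}c) finishes the proof.\qed

\subsection{Proof of Theorem~\ref{thMain}c)}

By Lemma~\ref{lemBasic}b,d) it suffices to find an l.c.\ homeomorphism. For closed manifolds, Theorem~\ref{thMain}b) provides one.

If $M$ has boundary, attach an external collar to obtain $M_\infty=M\cup(\partial M\times[0,\infty))$. A boundary chart into $\{y_n\le0\}$ extends over the collar, using the collar parameter as last coordinate. A transition map $\tau$ then extends to
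\[
(y',t)\mapsto\tau\big(y',\min(t,0)\big)+\big(0,\max(t,0)\big),
\]
so $M_\infty$ is an l.c.\ manifold. For $s:\partial M\to[0,\infty)$ put $M_s=M\cup\{(x,t):t\le s(x)\}$.

\textsc{Connelly}'s collar construction \cite{Connelly} gives an l.c.\ homeomorphism $M\to M_1$, as follows. Choose finitely many boundary charts whose images contain $[-1,1]^{n-1}\times[-1,0]$ and whose open bases $(-1,1)^{n-1}\times\{0\}$ cover $\partial M$. Normalized piecewise linear bump functions give an l.c.\ partition of unity $(\lambda_i)$ on $\partial M$ with compact supports in these bases. Put $s_i=\lambda_1+\dots+\lambda_i$. In the $i$-th extended chart, stretch each vertical interval $[-1,s_{i-1}(x)]$ affinely onto $[-1,s_i(x)]$, and use the identity elsewhere. This is an l.c.\ homeomorphism $M_{s_{i-1}}\to M_{s_i}$. Compose these maps. The same applies to $N$.

Now let $h:M\to N$ be a homeomorphism. By b), approximate $h|_{\partial M}$ by an l.c.\ homeomorphism $g:\partial M\to\partial N$, so closely that the two are isotopic. Extend $h$ to a homeomorphism $M_\infty\to N_\infty$, using the isotopy on $\partial M\times[0,\frac12]$ and $g\times\id$ beyond. This extension is l.c.\ near $\partial M\times[1,\infty)$. By b) there is an l.c.\ homeomorphism $M_\infty\to N_\infty$ which agrees with it there, and which therefore maps $M_1$ onto $N_1$.\qed

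\section{Computable Parametrization and Local Contractibility}\label{secSubsets}

A non-empty compact set $X\subseteq\IR^m$ is \emph{computable} if its distance function is. \textsc{Miller} \cite{Miller} showed, in his study of embedded spheres and balls, that having a computable parametrization is a stronger requirement. He announced a characterization in terms of computable local contractibility and deferred the proof to a sequel. We prove a characterization of this kind for all closed manifolds.

Call $X$ \emph{computably locally contractible} if there is a computable $\mu:\IN\to\IN$ such that $X\cap C(x,2^{-\mu(k)})$ contracts within $X\cap C(x,2^{-k})$ for all $x\in X$ and $k\in\IN$. The contractions themselves need not be computable.

\begin{theorem}\label{thSubsets}
Let $X\subseteq\IR^m$ be homeomorphic to a closed manifold, and let $M$ be any computable manifold homeomorphic to $X$. The following are equivalent.
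\begin{enumerate}
\item[a)] There is a computable homeomorphism $M\to X$.
\item[b)] $X$ is computable and computably locally contractible.
\item[c)] $X$ is a computable local retract.
\item[d)] Every homeomorphism $M\to X$ is a uniform limit of computable ones.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication d)$\Rightarrow$a) is trivial.

\smallskip\noindent
c)$\Rightarrow$d). By Theorem~\ref{thChart} with $D=\emptyset$, every point of $X$ has a chart which is l.c.\ as a map on a subset of $\IR^m$. Its inverse is l.c.\ by Lemma~\ref{lemBasic}b). These charts form an l.c.\ atlas for which the inclusion into $\IR^m$ is l.c. Now apply Theorem~\ref{thMain}b). The resulting maps are computable, as in Lemma~\ref{lemBasic}d).

\smallskip\noindent
a)$\Rightarrow$b). There are finitely many computable injections $\psi_i:C(0,2)\to X$ such that the sets $\psi_i(C(0,1))$ cover $X$. So $X$ is computable. Fix a rational $\beta>0$ such that $X\cap C(x,\beta)\subseteq\psi_i(C(0,2))$ whenever $x\in\psi_i(C(0,1))$. Given $k$, search for $l$ and $\mu$ with $2^{-\mu}\le\beta$ such that, for all $i$ and all $y,y'\in C(0,2)$,
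\begin{align*}
|y-y'|\le2^{-l}&\ \Longrightarrow\ |\psi_i(y)-\psi_i(y')|<2^{-k},\\
|\psi_i(y)-\psi_i(y')|\le2^{-\mu}&\ \Longrightarrow\ |y-y'|<2^{-l}.
\end{align*}
Both conditions are semi-decidable, and such numbers exist by compactness. Straight-line contraction in the parameter cube shows that $\mu(k)=\mu$ works.

\smallskip\noindent
b)$\Rightarrow$c). We first show that there is a computable $\nu$ with $\nu(k)\ge k$ such that, for each $k$,
\begin{equation}\label{eqRetract}
\text{there is a continuous retraction $\pi_k:X^{2^{-\nu(k)}}\to X$ with $|\pi_k-\id|<2^{-k}$.}
\end{equation}
This is the classical extension over skeleta \cite{Borsuk}, with its estimates recorded.

Assume $\mu$ strictly increasing. For small $t>0$ let $\omega(t)=2^{1-l}$, where $l$ is maximal with $t\le2^{-\mu(l)}$, and put $\omega(0)=0$. A map from the boundary of a simplex into $X$ whose image has diameter $t$ then extends over the simplex with image of diameter at most $\omega(t)$.

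Triangulate $\IR^m\setminus X$ so that no simplex has diameter larger than its distance from $X$. Send each vertex to a nearest point of $X$. Extend in the way just described, skeleton by skeleton, over the simplices near $X$. For a simplex at distance at most $t$ from $X$, the images of the vertices have diameter at most $5t$. Its points are therefore moved by at most $3t+\Phi^m(5t)$, where $\Phi^m$ is the $m$-th iterate of $\Phi(s)=s+2\omega(s)$. This bound is defined for small $t$ and tends to zero at a computable rate. So the map extends continuously by the identity on $X$, and \eqref{eqRetract} follows.

Now fix $x_0\in X$ and a rational closed cube $I$ in the domain of $\pi_0$ with $x_0\in\inte I$. Let $\mathcal R$ be the set of continuous maps $I\to X$ that fix $I\cap X$ pointwise. It is non-empty and closed under uniform limits. Put $\delta_k=2^{-\nu(k)-1}$. Call a polynomial $p:\IR^m\to\IR^m$ \emph{$k$-accepted} if
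\[
\dist(p(y),X)<\delta_k\ \text{ on }I\qquad\text{and}\qquad|p(y)-y|<\delta_k\ \text{ on }I\cap X .
\]
This is semi-decidable, and it holds for all polynomials close enough to a member of $\mathcal R$.

Conversely, let $p$ be $k$-accepted. Tietze's theorem gives $q:I\to\IR^m$ with $|q|\le\delta_k$ and $p+q=\id$ on $I\cap X$. Then $\pi_k\circ(p+q)$ belongs to $\mathcal R$ and is within $2^{1-k}$ of $p$. Consequently a search produces a sequence of $k$-accepted polynomials $p_k$ with $|p_{k+1}-p_k|<2^{2-k}$ on $I$. Its limit is a computable member of $\mathcal R$.
\qed\end{proof}

This applies to triangulated manifolds even when the triangulation is not a PL structure.

\begin{corollary}
Let $X$ and $Y$ be compact polyhedra with rational vertices that are closed topological manifolds. Then every homeomorphism $X\to Y$ is a uniform limit of computable homeomorphisms. In particular, the double suspension of a PL homology $n$-sphere is computably homeomorphic to $S^{n+2}$.
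\end{corollary}

\begin{proof}
Such a polyhedron is a computable set and a Lipschitz retract of a neighborhood. So it satisfies Theorem~\ref{thSubsets}b) with $\mu(k)=k+\text{const}$. By Theorem~\ref{thMain}a) there is a computable manifold $M$ homeomorphic to $X$. Apply Theorem~\ref{thSubsets}a) to $X$, Theorem~\ref{thSubsets}d) to $Y$, and Lemma~\ref{lemBasic}b). The last assertion uses the double suspension theorem of Edwards and Cannon \cite{Cannon}.
\qed\end{proof}

\section{Conclusion}

The classification of compact computable manifolds up to computable homeomorphism coincides with that of compact topological manifolds up to homeomorphism. In contrast to the smooth, PL and Lipschitz categories, no dimension is exceptional.

\begin{remark}
For non-compact manifolds, the word ``locally'' cannot be removed from Theorem~\ref{thMain}a), even if infinite atlases described by a single program are allowed. There are only countably many programs, but uncountably many open surfaces \cite{Richards}.
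\end{remark}

Our algorithms use finite advice, including the constants of Lemma~\ref{lemScale} and a first approximation to the given chart. They proceed by unbounded search, so the proofs give no bound on running time. In particular, we do not know whether the $E_8$ manifold has an atlas whose transition maps are computable in polynomial time.

\begin{thebibliography}{99}
\bibitem{AC} M.A. Aguilar, R. Conde: Computable structures on topological manifolds. arXiv:1703.04075 (2017).
\bibitem{Borsuk} K. Borsuk: \emph{Theory of Retracts}. PWN, Warsaw (1967).
\bibitem{Brown} M. Brown: Locally flat imbeddings of topological manifolds. Ann. of Math. 75 (1962) 331--341.
\bibitem{Cannon} J.W. Cannon: Shrinking cell-like decompositions of manifolds. Codimension three. Ann. of Math. 110 (1979) 83--112.
\bibitem{Cernavskii} A.V. \v{C}ernavski\u{\i}: Local contractibility of the group of homeomorphisms of a manifold. Mat. Sbornik 79 (1969) 307--356.
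\bibitem{CF} T.A. Chapman, S. Ferry: Approximating homotopy equivalences by homeomorphisms. Amer. J. Math. 101 (1979) 583--607.
\bibitem{CK} J. Cheeger, J.M. Kister: Counting topological manifolds. Topology 9 (1970) 149--151.
\bibitem{Connelly} R. Connelly: A new proof of Brown's collaring theorem. Proc. Amer. Math. Soc. 27 (1971) 180--182.
\bibitem{DS} S.K. Donaldson, D.P. Sullivan: Quasiconformal 4-manifolds. Acta Math. 163 (1989) 181--252.
\bibitem{EK} R.D. Edwards, R.C. Kirby: Deformations of spaces of imbeddings. Ann. of Math. 93 (1971) 63--88.
\bibitem{FW} S. Ferry, S. Weinberger: Curvature, tangency, and controlled topology. Invent. Math. 105 (1991) 401--414.
\bibitem{Freedman} M.H. Freedman: The topology of four-dimensional manifolds. J. Differential Geom. 17 (1982) 357--453.
\bibitem{FQ} M.H. Freedman, F. Quinn: \emph{Topology of 4-Manifolds}. Princeton University Press (1990).
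\bibitem{HM} M. Harrison-Trainor, A. Melnikov: An arithmetic analysis of closed surfaces. Trans. Amer. Math. Soc. 377 (2024).
\bibitem{Iljazovic} Z. Iljazovi\'c: Compact manifolds with computable boundaries. Log. Methods Comput. Sci. 9(4:19) (2013).
\bibitem{Jak2} W. Jakobsche: Approximating homotopy equivalences of surfaces by homeomorphisms. Fund. Math. 118 (1983) 1--9.
\bibitem{Jak3} W. Jakobsche: Approximating homotopy equivalences of 3-manifolds by homeomorphisms. Fund. Math. 130 (1988) 157--168.
\bibitem{KS} R.C. Kirby, L.C. Siebenmann: \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}. Princeton University Press (1977).
\bibitem{Manolescu} C. Manolescu: Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture. J. Amer. Math. Soc. 29 (2016) 147--176.
\bibitem{Miller} J.S. Miller: Effectiveness for embedded spheres and balls. Electron. Notes Theor. Comput. Sci. 66(1) (2002).
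\bibitem{Richards} I. Richards: On the classification of noncompact surfaces. Trans. Amer. Math. Soc. 106 (1963) 259--269.
\bibitem{Sullivan} D. Sullivan: Hyperbolic geometry and homeomorphisms. In: \emph{Geometric Topology}, Academic Press (1979) 543--555.
\bibitem{Weihrauch} K. Weihrauch: \emph{Computable Analysis}. Springer (2000).
\bibitem{Ziegler} M. Ziegler: Effectively open real functions. J. Complexity 22 (2006) 827--849.
\end{thebibliography}
\end{document}
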